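# The converse of the Chern–Gauss–Bonnet theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed connected manifold of even dimension at least four, the Gauss–Bonnet integrand and the volume form of a smooth metric can be prescribed simultaneously, subject only to the Chern–Gauss–Bonnet formula. The solutions are $C^0$-dense among metrics with that volume form. This answers the question on prescribing the Euler form posed in Kazdan's CBMS lectures.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n=2m$. Normalize the Gauss–Bonnet integrand so that
$$\int_M \operatorname{Pf}(g)\,d\mathrm{vol}_g=(2\pi)^m\chi(M).$$
Is this the only restriction on the Euler form $(2\pi)^{-m}\operatorname{Pf}(g)\,d\mathrm{vol}_g$, or on the function $\operatorname{Pf}(g)$?

**Previous results.** For surfaces the answer is yes, by Wallach–Warner [WW] for forms and Kazdan–Warner [KW] for functions. The higher-dimensional problem for forms is posed in [K, p. 3]; see also [CC].

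Gluck [Gl] realized positive functions on spheres using convex hypersurfaces. Conformal methods give positive integrands on certain four-manifolds of positive Yamabe invariant [CGY]. If one metric with nowhere vanishing Euler form is known, Moser's theorem realizes all nowhere vanishing forms in its class.

The closest work is by Cruz and Cruz [CC]. In dimension four, when the kernel of the Paneitz operator consists of constants, they prescribe $(Q+\frac14|W|^2)\,d\mathrm{vol}$. This is a linear problem. Their form differs from a multiple of the Euler form by a term in $\Delta\mathrm{Scal}$, so it does not prescribe the Pfaffian. I know of no earlier general existence result even for $\operatorname{Pf}\equiv0$ when $\chi(M)=0$.

**Theorem 1.** *Let $n=2m\ge4$. Let $g_0$ be a smooth metric on $M$, and let $f\in C^\infty(M)$ satisfy $\int_M f\,d\mathrm{vol}_{g_0}=(2\pi)^m\chi(M)$. Then $g_0$ is a uniform limit of smooth metrics $g$ with*
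$$\operatorname{Pf}(g)=f,\qquad d\mathrm{vol}_g=d\mathrm{vol}_{g_0}.$$

**Corollary 2.** *Let $n\ge4$ be even.*

1. *If $M$ is oriented, every smooth $n$-form with integral $\chi(M)$ is the Euler form of a metric.*
2. *A smooth function is the Gauss–Bonnet integrand of a metric if and only if it has the sign of $\chi(M)$ somewhere (when $\chi(M)\neq0$), or changes sign or vanishes identically (when $\chi(M)=0$).*
3. *Metrics with constant Gauss–Bonnet integrand are $C^0$-dense in all metrics.*

Parts 1 and 3 are immediate. The condition in part 2 says exactly that $\int f\mu=(2\pi)^m\chi(M)$ for some positive density $\mu$.

**The idea.** Kupferman and Maor [KM] showed that increasingly dense curvature dipoles decouple a connection from its metric: the metrics converge, but the Levi-Civita connections converge to a connection with torsion. On a surface the connection form is a primitive of the Euler form. We carry out this decoupling for Chern's primitive in higher dimensions. Thin layers of alternating curvature barely change the metric, but give that primitive a prescribed weak limit. The layers are built by convex integration, and a Nash–Moser argument makes the equation exact.

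Besides standard facts, we use two theorems.

**(G)** [Gr, §2.4.3; S]. Let $\mathcal R$ be an open condition on 2-jets of sections of a bundle. A *principal subspace* consists of the jets differing from a given jet by $\zeta\otimes\zeta\otimes A$, with the covector $\zeta$ fixed. Suppose $\mathcal R$ is *ample*: each component of its intersection with a principal subspace has that subspace as its convex hull. Suppose a section of $\mathcal R$ lies over $g$ and equals $j^2g$ near a closed set. Then $g$ is a $C^0$-limit of solutions of $\mathcal R$ that equal $g$ near that set.

**(H)** [H, II.1.3, II.2.2, III.1.1.3]. A smooth tame map of tame Fréchet spaces whose derivative has a smooth tame family of right inverses has smooth local right inverses. Smooth sections over a compact domain that vanish to infinite order on its boundary form a tame space. Nonlinear differential operators are smooth tame maps.

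Throughout, $k=n-1$ and $\mu=d\mathrm{vol}_{g_0}$.

## 2. The Pfaffian as a conservation law

We multiply double forms by $(\omega\otimes\eta)(\omega'\otimes\eta')=(\omega\wedge\omega')\otimes(\eta\wedge\eta')$. Symmetric 2-tensors have type $(1,1)$, curvature tensors have type $(2,2)$, and these commute. The Hodge star identifies forms of top type with scalars, and $\operatorname{Pf}(g)=*R_g^m/m!$.

For a covector $\zeta$ put $\hat\zeta=\zeta\otimes\zeta$. Since $(\zeta\otimes1)\hat\zeta=0$, polynomials in a symmetric tensor are affine in the direction $\hat\zeta$. In dimension $k$, a form $W$ of type $(k-1,k-1)$ is a contravariant 2-tensor through $\langle W,A\rangle=*(WA)$.

Symmetric double forms satisfying the Bianchi identity are determined by their sectional values [Ku]. This gives:

**(F)** If $W\ne0$ is a product of symmetric 2-tensors and curvature tensors, of type $(d-p,d-p)$ in dimension $d$, then $\hat\theta_1\cdots\hat\theta_pW\ne0$ for some covectors $\theta_i$.

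Let $t$ be a function on $M$, let $M^\circ=\{dt\ne0\}$, and choose a vector field $\partial_t$ on $M^\circ$ with $dt(\partial_t)=1$. The level sets of $t$ in $M^\circ$ are called *slices*. Write
$$g=N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad K=\frac{\partial_th-\mathcal L_\beta h}{2N}.\tag{1}$$
Let $D$ and $R$ be the connection and curvature of $h$. By the Gauss equation, $R_g$ restricts to $\bar R=R-K^2/2$ on a slice. Define polynomials in $R$ and $K$ by
$$P=\frac{\bar R^{\,m-1}}{(m-1)!},\qquad \Phi=\int_0^KP\,dK,\qquad Q=P+K\Phi_R,$$
where subscripts denote formal derivatives. Then
$$\Phi_K=P,\qquad P_K=-KP_R,\qquad Q_K=\Phi_R.\tag{2}$$
We regard $\Phi$ as a scalar and $P,Q$ as symmetric contravariant tensors. The top-degree part of $\Phi$ in $K$ is a nonzero multiple of $\det K$. Those of $P$ and $Q$ are nonzero multiples of $\operatorname{cof}K$.

**Lemma 3.** *Put*
$$a=\Phi\sqrt h,\qquad V^i=\sqrt h\,\big(D_j(NQ^{ij})-\Phi\beta^i\big).\tag{3}$$
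*Then $\partial_ta+\operatorname{div}V=-\operatorname{Pf}(g)N\sqrt h$, where $\operatorname{div}V=\partial_iV^i$.*

*Proof.* First let $\beta=0$, and put $D'=\sum_j(1\otimes dx^j)D_j$. Let $\nu$ be the unit normal and $\Theta$ the curvature of the induced connection on $\nu^\perp$. Chern's transgression formula [C] reads
$$\operatorname{Pf}(g)\,d\mathrm{vol}_g=-d\big[\Phi|_{K=\nabla\nu,\ R=\Theta}\big].$$
Here $\nabla\nu=K-dt\cdot D'N$. The variation formula for Christoffel symbols, with $\partial_th=2NK$, gives $\Theta=R-dt\cdot D'(NK)$. By (2) and $D'R=0$, the bracket equals
$$\Phi-dt\cdot\big((D'N)P+D'(NK)\Phi_R\big)=\Phi-dt\cdot D'(NQ).$$
Taking $d$ proves the formula. For general $\beta$, replace $\partial_t$ by $\partial_t-\mathcal L_\beta$. ∎

Let $N(h)$ be the value of $N$ for which (1) has volume density $\mu$. With $N=N(h)$, our problem becomes
$$\partial_ta+\operatorname{div}V=F,\qquad F:=-f\mu/|dt|.\tag{4}$$

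## 3. Two algebraic lemmas

In dimension $k$, let $\mathcal T$ be the span of the forms $(1\otimes\theta)A$ with $A$ symmetric. It is the space of possible values of $D'K$, and is an irreducible $GL_k$-module of dimension $k(k^2-1)/3\ge n+2$. For $T\in\mathcal T$ put
$$C(\zeta,\eta)=*\big((\eta\otimes1)\,\hat\zeta\,T\,\bar R^{\,m-2}\big)/(m-2)!.$$
Note that $C(\zeta,\zeta)=0$.

**Lemma 4.** *In dimension $k$, each of the following has codimension at least $n+2$, over $\mathbb C$ and hence over $\mathbb R$:*

1. *$\{\bar R:\bar R^{\,m-1}=0\}$;*
2. *$\{\bar R:\hat\zeta H\bar R^{\,m-2}=0\}$, for fixed real $\zeta\ne0$ and positive definite $H$;*
3. *$\{(\bar R,T):C\equiv0\}$.*

*Proof.* We first show that, in dimension $d\ge2r+1\ge3$ and for nondegenerate $H$,
$$\operatorname{codim}\{R:H^{d-2r-1}R^r=0\}\ge3(d-r).\tag{5}$$
The set is a complex cone, so it suffices to bound its codimension inside the linear subspace $R=HA$, with $A$ symmetric. There the equation is the vanishing of the Newton matrix $N_r=\sum_i(-1)^i\sigma_{r-i}(A)A^i$, where powers are matrix powers.

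The identities
$$\operatorname{tr}N_r=(d-r)\sigma_r,\qquad \operatorname{tr}(AN_r)=(r+1)\sigma_{r+1},\qquad N_{r+1}=\sigma_{r+1}I-AN_r$$
give $\sigma_i=0$ for $i\ge r$. Thus $A$ has $e<r$ nonzero eigenvalues, counted with multiplicity. The equation $N_r=0$ then shows that its nilpotent Jordan blocks have size at most $r-e$.

Similar complex symmetric matrices are orthogonally similar [Ga]. If $q_1(\lambda)\ge q_2(\lambda)\ge\cdots$ are the block sizes, the orthogonal orbit has codimension
$$\tfrac12(d+\dim\ker\operatorname{ad}A)=\sum_\lambda\sum_i i\,q_i(\lambda).$$
The nonzero eigenvalues contribute at least $e$, and supply at most $e$ parameters. The eigenvalue zero contributes at least $3(d-e)-2q_1(0)-q_2(0)\ge3(d-r)$. This proves (5).

Since $3m\ge n+2$, part 1 follows. So does part 2, by restriction to $\ker\zeta$; that set is empty if $m=2$.

For part 3, the locus $T=0$ has large enough codimension. For $T\ne0$, the projective orbit closure of $T$ contains the highest weight vector $T_0=\hat e_1(1\otimes e_2)$. By semicontinuity it suffices to bound the fibre over $T_0$. This fibre is empty if $m=2$.

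Let $m\ge3$. Let $R'$ be the part of $\bar R$ involving only $e_3,\dots,e_k$. Let $(e_2\otimes1)T'$ be the part involving no $e_1$, and $e_2$ only in the first factor. The components $R'$ and $T'$ are independent.

Taking $\eta=e_2$ gives $R'^{\,m-2}=0$, of codimension at least $3m-3$ by (5). Taking $\eta,\zeta$ in the span of $e_3,\dots,e_k$ gives
$$(\eta\otimes1)\hat\zeta\,T'R'^{\,m-3}=0.$$
If $R'^{\,m-3}\ne0$, restrict $\eta,\zeta,T'$ to a three-dimensional space supplied by (F). The case $m=2$ then gives eight independent linear conditions on $T'$. The remaining locus $R'^{\,m-3}=0$ is empty or has codimension at least $3m$, by (5). ∎

A quadratic form is *indefinite* if it takes both signs; it may be degenerate.

**Lemma 5.** *There is a curvature tensor $R_0$ on $\mathbb R^n$ with $R_0^m=0$ such that $P$, formed from the restriction of $R_0$ to any hyperplane, is indefinite.*

*Proof.* We need $E(\xi,\eta)=*(\hat\xi\hat\eta R_0^{m-1})/(m-1)!$ to be indefinite in $\eta$ for each $\xi\neq0$.

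For $n=4$, take the standard hyperkähler forms $\omega_i$, with complex structures $J_i$, and an anti-self-dual form $\omega'$ of the same length. Put
$$R_0=\omega_1\otimes\omega_1-\omega_2\otimes\omega_2+\omega_3\otimes\omega'+\omega'\otimes\omega_3.$$
This satisfies the Bianchi identity and $R_0^2=0$. Moreover $E(\xi,J_1\xi)>0>E(\xi,J_2\xi)$.

For $n\ge6$, take a regular pentagon centred at the origin with vertex $(x_n,y_n)=(0,n-3)$. Let $(x_i,y_i)$, $i<n$, run through the other four vertices, using each at least once. Apply a shear $y\mapsto y+cx$ so that $\sum_{i<n}y_i/x_i=0$. Put
$$R_0=\sum_{i<j<n}\frac{\hat e_i\hat e_j}{x_ix_j}-\sum_{i<n}\frac{y_i}{x_i^2}\,\hat e_i\hat e_n.$$
Summing over perfect matchings gives $R_0^m=0$ and
$$E(e_i,e_j)=\frac{(n-5)!!}{x_1\cdots x_{n-1}}(x_iy_j+x_jy_i)\qquad(i\ne j).$$
With $X=\operatorname{diag}(x_i)$ and $Y=\operatorname{diag}(y_i)$, the form $E$ is therefore a nonzero multiple of
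$$X(\xi,\xi)Y(\eta,\eta)+Y(\xi,\xi)X(\eta,\eta)-2X(\xi,\eta)Y(\xi,\eta).$$

Every open half-plane bounded by a line through the origin contains at least two vertices. So every nontrivial combination of $X$ and $Y$ has at least two eigenvalues of each sign. If $X(\xi,\xi)$ and $Y(\xi,\xi)$ are not both zero, $E$ is thus indefinite already on $\{\eta:X(\xi,\eta)=0\}$.

If both vanish, then $X\xi$ and $Y\xi$ are independent. Otherwise $\xi$ would be supported on the indices of a single vertex, and they could not both vanish. The last term is then indefinite. ∎

## 4. Regular slices

We will correct errors by varying only $\beta$, which preserves volume and involves no $t$-derivatives. The relevant adjoint system, for a function $\psi$ and 1-forms $\alpha,\alpha'$ on a slice, is
$$d\alpha=0,\qquad D\alpha'=0,\qquad D_j(\psi P-\Phi_RS)^{ij}-\Phi\alpha^i=0,\tag{6}$$
where $S=\operatorname{sym}D\alpha$. The unknown $\alpha'$ is included for a separate use in §7.

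Modulo $d\alpha=0$, the form $D'S$ is algebraic in $R$ and $\alpha$. By (2), the last equation is then equivalent to the first-order equation
$$P^{ij}D_j\psi-*\big((dx^i\otimes1)(D'K)P_R\,w\big)+\Lambda^{ij}\alpha_j=0,\qquad w=S+\psi K,\tag{7}$$
with $\Lambda$ algebraic in $h,K,R$.

Let $J^s$ be the space of coordinate derivatives of $h$ of order at most $s+2$ and of $K$ of order at most $s$. The next result is an instance of Gromov's principle that generic underdetermined operators have differential right inverses [Gr, §2.3.8]. Our coefficients are not generic, so it needs a proof.

**Proposition 6.** *For some $s$ there is an algebraic set $\mathcal B\subset J^s$ of codimension at least $n+2$ with the following property. Near any jet outside $\mathcal B$, the operator (6) has a differential left inverse whose coefficients depend smoothly on finitely many derivatives of $h$ and $K$.*

*Proof.* Let $\mathcal A$ be the polynomial ring in all derivatives of $h$ and $K$, with $\det h$ inverted. Let $\mathcal M$ be the left $\mathcal A[\partial_1,\dots,\partial_k]$-module generated by the components of $u=(\psi,\alpha,\alpha')$, with relations (6). Put
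$$I=\{p\in\mathcal A:pu=0\text{ in }\mathcal M\}.$$
Each $p\in I$ gives a left inverse where $p\ne0$. It suffices to show that, for large $s$, the common zero set $Z_s$ of the elements of $I$ defined on $J^s$ has codimension at least $n+2$.

*Step 1: $I\neq0$.* Suppose otherwise, and let $\mathbb F$ be the fraction field of $\mathcal A$. Then $\mathbb F\otimes\mathcal M\ne0$. The fraction field of its symmetric algebra is a differential extension of $\mathbb F$ in which (6) has a nonzero solution.

A generic curvature tensor annihilates no nonzero covector. Hence $\alpha'=0$, and $w\ne0$ if $\psi=0$.

We count transcendence degrees over the field generated by the derivatives of $h$. Put $\nu_s=\binom{s+k}k$. Since $d\alpha=0$, the derivatives of $\psi,\alpha$ of order at most $s+1$ comprise at most $(2+o(1))\nu_s$ distinct elements. If $\psi=0$, the bound is $(1+o(1))\nu_s$.

If $\psi\ne0$, then $\operatorname{rank}w\ge2$. Otherwise $w$ is a rational function of at most $k$ of its entries. Then $K=(w-S)/\psi$ and the algebraic independence of the derivatives of $K$ would give $k(k+1)/2\le k+2$, which is false for $k\geq3$.

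For an indeterminate covector $\zeta$, the symbol of (7) as an equation *for $K$* is, up to sign,
$$\sigma(\eta,A)=*\big((\eta\otimes\zeta)AP_Rw\big).$$
Put $G(\eta,\eta')=*((\eta\otimes\eta')\hat\zeta P_Rw)$. We have
$$\sigma(\eta,\zeta\otimes\eta'+\eta'\otimes\zeta)=-G(\eta,\eta'),\qquad \sigma(\zeta,A)=\langle G,A\rangle,\qquad G(\zeta,\cdot)=0.$$
So $\rho:=\operatorname{rank}\sigma\ge\operatorname{rank}G+1$ whenever $G\neq0$.

If $m=2$, then $\operatorname{rank}G=\min(\operatorname{rank}w,2)$.

If $m\ge3$, then $\operatorname{rank}G\ge2$ for all $w\ne0$. Indeed, failure is a Zariski closed condition on $\bar R$, so it suffices to check $\bar R=h^2$ over $\mathbb C$. There $*(P_Rw)$ is a nonzero multiple of $h\tilde w$, where $\tilde w=w-\frac12(\operatorname{tr}w)h\ne0$. Thus $G$ is proportional to
$$h(\zeta,\zeta)\tilde w+\tilde w(\zeta,\zeta)h-h\zeta\otimes\tilde w\zeta-\tilde w\zeta\otimes h\zeta.$$
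If $\tilde w$ is a multiple of $h$, take $\zeta$ non-null. Otherwise take $\zeta$ null with $\tilde w(\zeta,\zeta)\ne0$. Either choice gives rank at least $k-2$.

Therefore $\rho\ge3$ if $\psi\ne0$, and $\rho\ge2$ if $\psi=0$. Differentiating (7) up to $s$ times expresses $\rho\nu_s$ derivatives of $K$, of order at most $s+1$, rationally through the remaining ones and the derivatives of $h,\psi,\alpha$. For large $s$ this contradicts the algebraic independence of the derivatives of $K$.

*Step 2: the codimension.* Work over $\mathbb C$. Let $\mathcal U=\{P\ne0,\ C\not\equiv0\}$, where $T=D'K$. By Lemma 4 its complement has codimension at least $n+2$. We show that $\operatorname{codim}(Z_s\cap\mathcal U)\to\infty$.

These codimensions are nondecreasing. If they are bounded, then eventually every component of least codimension is the preimage of one at the previous order. There is then an irreducible variety $W$, meeting $\mathcal U$, whose preimage is a component of $Z_s$ for all large $s$.

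Let $\mathfrak p\supset I$ be its prime ideal in $\mathcal A$. Then $\mathcal M_{\mathfrak p}\ne0$. By the Nullstellensatz, some power of each $p\in\mathfrak p$ kills $u$ in $\mathcal M_{\mathfrak p}$.

We claim that some $p\in\mathfrak p$ has total gradient $\zeta=(\partial_ip)$ satisfying
$$P(\zeta,\zeta)\not\equiv0,\qquad C(\zeta,\cdot)\not\equiv0\qquad\text{on }W.\tag{8}$$
By Step 1, $W$ is a proper subvariety. Take the least $s\ge-2$ such that $W$ comes from $J^s$. By minimality, some $p\in\mathfrak p$ defined on $J^s$ has a partial derivative in a top-order variable that is not identically zero on $W$. Over a generic point of $W$, varying the variables of the next order therefore moves $\zeta$ over all of $\mathbb C^k$.

- If $s\ge1$, these variations leave $P$ and $C$ fixed, which proves (8).
- If $s=0$, vary only the third derivatives of $h$ and the totally symmetric part of $\partial K$. This still moves $\zeta$ freely and fixes $P$ and $C$.
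- If $s<0$, then $\zeta$ is independent of $K$ and $\partial K$, which are unconstrained. A generic choice of them gives (8), as the terms of top degree in $K$ show.

Now we use the pole-order argument familiar from Kashiwara's lemma. Let $r\ge1$ be least with $p^ru=0$ in $\mathcal M_{\mathfrak p}$. Differentiation gives $p^r\partial_iu=-r\zeta_ip^{r-1}u$. Multiply the first-order relations by $p^r$. Writing $p^{r-1}u=(\psi_1,\alpha_1,\alpha_1')$, we obtain $\alpha_1'=0$, $\alpha_1=\varphi\zeta$ for some $\varphi\in\mathcal M_{\mathfrak p}$, and
$$\psi_1P\zeta-\varphi\,C(\zeta,\cdot)=0.$$
Contracting with $\zeta$ gives $\psi_1=0$. Then (8) gives $\varphi=0$. This contradicts the choice of $r$. ∎

Call $(h,K)$ *regular* at a point if its jet along the slice avoids $\mathcal B$ in some chart. This is an open condition.

Slice tensors may now depend on a parameter $\tau\in S^1=\mathbb R/\mathbb Z$. Consider $y=(h,v,\beta,\varpi)$, where $v$ is a symmetric 2-tensor and $\varpi$ is a skew contravariant tensor density. Using (3), set
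$$N=N(h),\qquad K=\frac{v-\mathcal L_\beta h}{2N},\qquad \mathcal D(y)=(a,\ V+\operatorname{div}\varpi).$$
This operator differentiates only along slices. Note that $\operatorname{div}\operatorname{div}\varpi=0$.

**Lemma 7.** *Let $Y\subset M^\circ\times S^1$ be a compact smooth domain. Let $y_p$ and $r_p$ be smooth families, $p\in\mathbb R^d$, with $y_0$ regular on $Y$, $r_0=0$ and $\operatorname{supp}r_p\subset Y$. For small $p$ there are $z_p=(0,0,\beta_p,\varpi_p)$, supported in $Y$ and tending to zero in $C^\infty$ as $p\to0$, such that*
$$\mathcal D(y_p+z_p)=\mathcal D(y_p)+r_p.$$

*Proof.* Linearize in $(\beta,\varpi)$, so that $\delta K=-N^{-1}\operatorname{sym}D\delta\beta$. Pair with a function $\varphi$ and a 1-form $\alpha$, and put $\psi=(\varphi-\alpha(\beta))/N$. By (2), the terms containing $\delta\beta$ integrate to
$$\int\big(-\langle\psi P-\Phi_RS,D\delta\beta\rangle-\Phi\,\alpha(\delta\beta)\big)\sqrt h.$$
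The term containing $\delta\varpi$ gives $d\alpha$. So the adjoint is the $(\psi,\alpha)$-part of (6).

Transpose the left inverses from Proposition 6, precompose them with a partition of unity, and sum. This gives a differential right inverse of the linearization for all data near $y_0$ on $Y$. It is smooth tame and preserves infinite-order vanishing on $\partial Y$. Apply (H) to $(p,z)\mapsto(p,\mathcal D(y_p+z)-\mathcal D(y_p))$. ∎

**Lemma 8.** *Let $X\subset M^\circ$ be a compact domain. Suppose that $h$ and $a=a(h,K)$ are independent of $\tau$, that $P\neq0$ on $X\times S^1$, and that $(h,K)$ is regular on $\partial X\times S^1$. Then there is a smooth finite-dimensional family $(h_p,K_p,U_p)$ such that:*

- *it equals $(h,K,0)$ for $p=0$, and also outside a fixed compact subset of $\operatorname{int}X$;*
- *$h_p$ and $U_p$ are independent of $\tau$, and so is $K_p$ if $K$ is;*
- *$a(h_p,K_p)=a+\operatorname{div}U_p$;*
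- *$(h_p,K_p)$ is regular on $X\times S^1$ for almost every small $p$.*

*Proof.* Take small $\tau$-independent $(\delta h,A,U)$, compactly supported in $\operatorname{int}X$. Since $\Phi_K=P\ne0$, there is a unique small function $u$ with
$$a(h+\delta h,\ K+A+uP^\flat)=a+\operatorname{div}U.$$
At a given $(x,\tau)$, every first-order variation of the slice jet of $(h,K)$ arises in this way. Indeed, $\delta h$ and $A$ are arbitrary, and $\operatorname{div}U$ can match the resulting jet of $\delta a$.

By compactness, finitely many parameters make the jet map a submersion near the non-regular set. Since $\operatorname{codim}\mathcal B>n+1$, parametric transversality finishes the proof. ∎

## 5. A background metric

**Lemma 9.** *Let the critical points of $t$ lie in the interior of a closed ball $B$. Any metric with $P$ indefinite near $\partial B$ is a $C^0$-limit of metrics that agree with it near $B$ and have $P$ indefinite outside $B$.*

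*Proof.* We verify the hypotheses of (G).

*Ampleness.* On a principal subspace, $\bar R$ changes by $\hat\zeta A$, with $\zeta$ and $A$ restricted to the slice. So $P$ varies affinely over a space $P_0+\mathcal V$.

If $\mathcal V=0$ there is nothing to prove. Otherwise apply (F) to $\hat\zeta\bar R^{\,m-2}$. It gives a plane on whose symmetric tensors the pairing $*(AA'\hat\zeta\bar R^{\,m-2})$ is nondegenerate. Hence $\dim\mathcal V\ge3$.

Let $P_0$ be indefinite. The positive definite $H$ with $\langle P_0,H\rangle=0$ span a hyperplane, so the subspaces $\mathcal V\cap H^\perp$ span $\mathcal V$. Each set $(P_0+(\mathcal V\cap H^\perp))\setminus\{0\}$ is connected and consists of indefinite forms. The convex hull of their union is $P_0+\mathcal V$. This proves ampleness.

*A formal solution.* The second derivatives of a metric can produce any $\bar R$. So we must extend $\bar R$ from a collar of $\partial B$, keeping $P$ indefinite. Start with any extension.

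Suppose $P$ is indefinite on a compact set $A_0$, and let $A_1$ be a compact set near which there is a nowhere zero slice covector $\zeta$. We make $P$ indefinite on $A_0\cup A_1$, changing $\bar R$ arbitrarily little on $A_0$.

Choose a positive definite field $H$ with $\langle P,H\rangle=0$ near $A_0$. There this equation defines a smooth hypersurface in the pairs $(\bar R,H)$. By Lemma 4(2) and transversality, a small perturbation preserving the equation near $A_0$ achieves $\hat\zeta H\bar R^{\,m-2}\ne0$ near $A_1$.

Near $A_1$, the function $A\mapsto\langle P(\bar R+\hat\zeta A),H\rangle$ is now affine and nonconstant. Take its zero $A$ of least norm, and add $\hat\zeta A$ to $\bar R$, with a cutoff equal to one near $A_1$. Nothing changes near $A_0$.

Near $A_1$ the section now lies in the smooth part of the hypersurface $\langle P,H\rangle=0$. By Lemma 4(1), a small perturbation within it makes $P\ne0$ on $A_1$. Thus $P$ is indefinite there.

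Repeat finitely often, then interpolate back to the original section on the collar. ∎

**Proposition 10.** *There are a Morse function $t$, a field $\partial_t$, a compact smooth domain $X\subset M^\circ$, and $\tau$-independent slice data $h,K_1,V_1$ with the following properties. Here $K_0,V_0$ are the quantities (1), (3) of $\bar g=N(h)^2dt^2+h$.*

1. *$\bar g$ extends to a smooth metric on $M$, as $C^0$-close to $g_0$ as we wish.*
2. *$(K_1,V_1)=(K_0,V_0)$ outside a compact subset of $\operatorname{int}X$.*
3. *$\partial_ta(h,K_1)+\operatorname{div}V_1=F$ on $M^\circ$.*
4. *On $X$, the pair $(h,K_1)$ is regular and $P(h,K_1)$ is indefinite.*

*Proof.* *Step 1: the Morse function.* Take $t$ self-indexing, with one local minimum and one local maximum. Its nonempty slices are connected. Going up through indices at most $n-2$, the attaching spheres have codimension at least two in the level sets. For index $n-1$, argue downwards from the maximum.

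Choose an embedded ball containing all critical points and a gradient line from the minimum to the maximum. Straighten a flow box around a long subarc, using the disc theorem. We obtain a chart on the Euclidean ball $B_3$ such that:

- $B_1$ contains all critical points and a closed solid cylinder $T$ parallel to the $x_n$-axis;
- near $T$, $t$ is a nonconstant affine function of $x_n$;
- $t(M\setminus B_1)\subset\operatorname{int}t(T)$.

Put $C_0=(M\setminus B_1)\cup T$. There is a compact $C_1\subset M^\circ$ such that every smooth slice density supported in $C_0$, with zero integral on each slice, is $\operatorname{div}U$ for a smooth $U$ supported in $C_1$. To see this, enclose $C_0$, near each level, in the product of an interval and a compact connected domain of that slice. Apply the compactly supported Poincaré lemma with parameter, and a partition of unity in $t$.

Choose $X$ with $C_0\cup C_1\subset\operatorname{int}X$. Then $\partial X\subset B_1\setminus T$.

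Fix a chart $\phi$ in which $\mu$ is Lebesgue measure and $g_0$ is Euclidean at the origin. After reflecting $\phi$ if necessary, the disc theorem lets us move all the preceding objects by a diffeomorphism so that their chart becomes $x\mapsto\phi(\delta x)$. Here $\delta>0$ is arbitrarily small, and $t|_{B_3}$ does not depend on $\delta$.

*Step 2: an exact solution on the ball.* Choose a trace-free symmetric tensor $q$, quadratic in $x$, whose linearized curvature is the tensor $R_0$ of Lemma 5. A trace can always be removed by adding a Lie derivative of the Euclidean metric.

For trace-free $\gamma$, the metric $\delta^2\exp(\kappa\gamma)$ has volume density $\mu$. Its Pfaffian is $f$ precisely when
$$\kappa^{-m}\operatorname{Pf}(\exp\kappa\gamma)=\tilde f,\qquad \tilde f=\kappa^{-m}\delta^2f(\phi(\delta x)).\tag{9}$$
The left side is smooth up to $\kappa=0$ and vanishes at $(\kappa,\gamma)=(0,q)$. Its linearization $L$ in $\gamma$ there has constant coefficients and is homogeneous of order two.

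The symbol of $L$ is proportional to $A\mapsto*(\hat\zeta AR_0^{m-1})$. For $\zeta\ne0$ this functional is nonzero by Lemma 5. It kills $\hat\zeta$, so it is nonzero on trace-free tensors. Hence $LL^*$ is strongly elliptic, and its Dirichlet problem on $B_3$ is uniquely solvable.

Let $b$ range over the trace-free polynomial solutions of $Lb=0$ of degree at most $s+2$. The implicit function theorem in a Sobolev space of high order solves (9) by
$$\gamma=q+b+L^*u(\kappa,b,\tilde f)$$
for small $(\kappa,b,\tilde f)$, with $u=0$ and $\partial_bu=0$ at the origin. These solutions are smooth in $B_3$ by elliptic regularity.

At each point of $\partial X$, the tensors $b$ realize every infinitesimal variation of the Euclidean slice jet in $J^s$. Indeed, the slice is noncharacteristic for $L$. Prescribe the tangential Cauchy data of $b$ freely, fix the trace with the normal component, and solve $Lb=0$ as a formal power series. Its Taylor truncations are again solutions, by homogeneity.

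After dividing the change of the slice jet by $\kappa$, this surjectivity persists for small parameters. Fix $\kappa>0$ small, then $\delta$ small, and then a generic small $b$. By transversality, the solution is regular on $\partial X$. By Lemma 5, $P$ is indefinite on $B_2\cap M^\circ$. The solution is also uniformly close to $g_0$.

Glue it to $g_0$ on $B_2\setminus B_{3/2}$ and apply Lemma 9. We get a metric $g^1$ close to $g_0$, equal to the exact solution near $\bar B_1$, with $P$ indefinite on $M^\circ$. Take $\partial_t$ orthogonal to its slices, and let $h,K^1,a^1,V^1$ be its slice data.

*Step 3: the slice integrals.* The density $F-\partial_ta^1-\operatorname{div}V^1$ is supported in $M\setminus B_1$. Its total integral is zero, by Lemma 3, the Chern–Gauss–Bonnet theorem and the hypothesis on $f$. So its slice integrals are $\ell'(t)$ for a smooth $\ell$ supported in $\operatorname{int}t(T)$.

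We change $K^1$ inside $T$ to $K_1$ so that
$$\int_{\text{slice}}\big(a(h,K_1)-a^1\big)=\ell(t).\tag{10}$$
Since $a$ is scale invariant, we may omit the factor $\delta^2$. On $T$ we then have $K^1=O(\kappa)$. For any $K=O(\kappa)$ we have $\Phi=O(\kappa^m)$, and $\kappa^{1-m}P$ is close to a fixed indefinite form $P_*$. Choose a constant covector $\theta$ with $P_*(\theta,\theta)\neq0$.

Take a cutoff $\chi_1(t)\chi_2(x')$ supported in $T$, with $\chi_1=1$ on $\operatorname{supp}\ell$. Take a nonzero bump function $\rho(x')\ge0$ supported in $\{\chi_2=1\}$. Set
$$K_1=(1-\chi_1\chi_2)K^1+c(t)\rho\,\hat\theta.$$
Equation (10) is affine in $c(t)$, with slope comparable in size to $\kappa^{m-1}$. It determines a smooth $c$, which vanishes where $\chi_1=0$.

Where $\chi_1\ne1$ we have $\ell=0$, so $c=O(\kappa)$. Where $\chi_1=1$ and $\rho\ne0$ we have $K_1^2=0$, so $P(h,K_1)=P(h,0)$. At all other points of $T$, $K_1=O(\kappa)$. Thus $P(h,K_1)$ is indefinite.

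By (10) and Step 1, we can change $V^1$ on $C_1$ to $V_1$ satisfying property 3. The lapse of $g^1$ equals $N(h)$ on $B_1$, and their ratio is uniformly close to one. This gives properties 1 and 2. Finally, apply Lemma 8 and replace $V_1$ by $V_1-\partial_tU_p$. This gives regularity on $X$ and preserves the other properties. ∎

## 6. Dipole layers with prescribed averages

Write $\langle\cdot\rangle$ for the average over $\tau$, and put $\Gamma(K)=(K,Q(h,K))$. The next lemma lets us prescribe the average flux independently of the average rate of change of the metric.

**Lemma 11.** *Let $z$ be any smooth section equal to $\Gamma(K_1)$ outside a compact subset of $\operatorname{int}X$. There is a smooth family $K(x,\tau)$, with $P(h,K)$ indefinite on $X\times S^1$, such that*
$$\Phi(h,K)=\Phi(h,K_1),\qquad\langle\Gamma(K)\rangle=z.$$
*It equals $K_1$ for $\tau$ in a fixed interval $J$, and for $x$ outside a compact subset of $\operatorname{int}X$.*

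*Proof.* First fix $x\in X$. Call $\theta$ *admissible* at $K$ if $P(\theta,\theta)=0$ and $P\theta\ne0$. Along the whole line $K+s\hat\theta$, the map $\Gamma$ is affine, while $\Phi$ and $P\theta$ are constant. In particular $P$ stays indefinite. Let $\mathcal S$ be the set reachable from $K_1$ by finitely many moves along such lines.

We claim that the convex hull of $\Gamma(\mathcal S)$ is the whole space. A quadratic form vanishing on the null cone of an indefinite form $P$ is a multiple of $P$. So the admissible $\hat\theta$ span $P^\perp$, the tangent space of the level set of $\Phi$. Composing small moves in a basis of these directions shows that $\mathcal S$ contains an open piece of that level set.

Suppose a linear functional $\lambda$ is bounded below on $\Gamma(\mathcal S)$. It is constant along each admissible line, hence on $\Gamma(\mathcal S)$. The polynomial $\Phi-\Phi(K_1)$ is irreducible of degree $k$, because the symmetric determinant is irreducible. It therefore divides $\lambda\circ\Gamma-\text{const}$, which has degree at most $k-1$ and must vanish. The leading term $\operatorname{cof}K$ of $Q$ forces the $Q$-part of $\lambda$ to vanish, and then $\lambda=0$. This proves the claim.

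Any element of $\mathcal S$ at $x_0\in\operatorname{int}X$ can be reached by a smooth family of loops in the level sets with $\langle\Gamma\rangle=\Gamma(K_1)$. Start with the constant loop. Inductively, suppose the loop is independent of $\tau$ on an interval away from $0$, for $x$ near $x_0$. Extend the next admissible covector to an admissible field $\theta(x)$, using $P\theta\ne0$. Add
$$\rho(x)\,c(\tau)\,\hat\theta(x).$$
Here $\rho$ is a cutoff near $x_0$. The function $c$ is supported in that interval, has mean zero, and takes the required constant value on a subinterval. This preserves $\Phi$, the indefiniteness of $P$, and $\langle\Gamma\rangle$.

Let $C'\subset\operatorname{int}X$ be the compact set outside which $z=\Gamma(K_1)$. By the claim and compactness, a finite concatenation of such families has $z(x)$ in the interior of the convex hull of $\Gamma(K(x,S^1))$ for every $x\in C'$. Its mean is still $\Gamma(K_1)$.

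Near each point of $C'$ there is therefore a smooth positive probability density $\omega(x,\tau)\,d\tau$ for which the mean is $z(x)$. Outside $C'$ the density $\omega=1$ works. Patch these densities by a partition of unity in $x$, and reparametrize each loop by $\int_0^\tau\omega$. ∎

## 7. Proof of Theorem 1

Take the data of Proposition 10. Call $y=(h,v,\beta,\varpi)$ an *averaged solution* if it agrees with the data $(h,\partial_th,0,0)$ of $\bar g$ outside $X\times S^1$ and, writing $\mathcal D(y)=(a,W)$,
$$\partial_\tau h=0,\qquad\partial_\tau a=0,\qquad\langle v\rangle=\partial_th,\qquad\partial_ta+\operatorname{div}\langle W\rangle=F.\tag{11}$$

**An averaged solution.** Transposing the left inverse of $D\alpha'$ in Proposition 6 gives a symmetric $\Sigma$ and a skew $\varpi$, compactly supported in $\operatorname{int}X$, with
$$\sqrt h\,D_j\Sigma^{ij}+(\operatorname{div}\varpi)^i=V_1^i-V_0^i.$$
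Apply Lemma 11 with $z=(K_0,\ Q(h,K_0)+\Sigma/N)$. Put $y_0=(h,2NK,0,0)$ and $\mathcal D(y_0)=(a,W_0)$. Then $a=a(h,K_1)$ and $\operatorname{div}\langle W_0\rangle=\operatorname{div}V_1$. So $y_0$ is an averaged solution. It is regular on $X\times J$ and on $\partial X\times S^1$.

**Making it regular everywhere.** Take the family from Lemma 8. Put $v_p=2N(h_p)K_p$ and write
$$\mathcal D(h_p,v_p,0,0)=(a+\operatorname{div}U_p,\ W_p).$$
Choose $c(\tau)$ of mean one, supported in $\operatorname{int}J$. Replace $v_p$ by
$$v_p+c(\tau)\big(\partial_th_p-\langle v_p\rangle\big).$$
By Lemma 7, applied on a compact domain in $X\times J$, we can choose small $\beta_p,\varpi_p$ so that the value of $\mathcal D$ becomes
$$\Big(a+\operatorname{div}U_p,\ \ W_p+c(\tau)\big(\langle W_0\rangle-\partial_tU_p-\langle W_p\rangle\big)\Big).$$
All conditions in (11) now hold again. For generic small $p$ the result is regular on $X\times S^1$: by openness on the domain of the correction, and by Lemma 8 elsewhere.

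Fix such a regular averaged solution $y=(h,v,\beta,\varpi)$, with $\mathcal D(y)=(a,W)$. Its $h$ is arbitrarily close to that of $\bar g$, and its $\beta$ is arbitrarily small.

**Making the layers dense.** Define the $\tau$-periodic fields
$$A=\int_0^\tau(v-\partial_th)\,d\tau',\qquad U=\int_0^\tau(W-\langle W\rangle)\,d\tau'.$$
Both are supported in $X\times S^1$. Put
$$h_\varepsilon=h+\varepsilon A,\quad v_\varepsilon=v+\varepsilon\partial_tA,\quad a_\varepsilon=a-\varepsilon\operatorname{div}U,\quad W_\varepsilon=W+\varepsilon\partial_tU.$$
By (11),
$$(\partial_t+\varepsilon^{-1}\partial_\tau)h_\varepsilon=v_\varepsilon,\qquad(\partial_t+\varepsilon^{-1}\partial_\tau)a_\varepsilon+\operatorname{div}W_\varepsilon=F.\tag{12}$$
For small $\varepsilon$, Lemma 7 on $X\times S^1$ gives $(\beta_\varepsilon,\varpi_\varepsilon)\to(\beta,\varpi)$ with
$$\mathcal D(h_\varepsilon,v_\varepsilon,\beta_\varepsilon,\varpi_\varepsilon)=(a_\varepsilon,W_\varepsilon).$$

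Now substitute $\tau=t/\varepsilon$. This commutes with $\mathcal D$, which differentiates only along slices. Let $g_\varepsilon$ be the metric (1) formed from $h_\varepsilon$, $\beta_\varepsilon$ and $N(h_\varepsilon)$. It equals $\bar g$ outside $X$, so it is smooth on $M$, and its volume density is $\mu$.

The first identity in (12) says that $v_\varepsilon$ is the actual $t$-derivative of its slice metric. The second is then equation (4). By Lemma 3, $\operatorname{Pf}(g_\varepsilon)=f$ on $M^\circ$, and by continuity on $M$.

Finally, choose $\bar g$ close to $g_0$, then $p$ small, then $\varepsilon$ small. This makes $g_\varepsilon$ arbitrarily close to $g_0$ in $C^0$. ∎
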